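\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\spinc}{\mathrm{Spin^c}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\osc}{osc}

\title{Projective Seifert surgeries and Heegaard Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Seifert fibered space obtained by surgery on a knot in $S^3$ fibers over the sphere or the projective plane. Using the Heegaard Floer correction terms, we show that in the second case there are at most two singular fibers. We also determine exactly which spaces with two singular fibers occur: there are four infinite families and three sporadic manifolds. Together with the known results on lens spaces and prism manifolds, this solves the realization problem for Seifert fibered spaces with non-orientable base.
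\end{abstract}

\maketitle

\section{Introduction}

In 1971, Moser computed the surgeries on torus knots and found that nearly all are Seifert fibered \cite{moser}. Two basic questions about general knots in $S^3$ have been open since then. How many singular fibers can a Seifert fibered surgery have? Which Seifert fibered spaces occur? The first homology of a knot surgery is cyclic, so the base must be $S^2$ or $\RP^2$. We answer both questions for $\RP^2$. We call an orientable Seifert fibered space over $\RP^2$ a \emph{projective Seifert space}.

A projective Seifert space with at most one singular fiber is a lens space, a prism manifold, or $\RP^3\#\RP^3$. Greene determined which lens spaces are knot surgeries \cite{greenelens}. Doig treated the prism manifolds with $|H_1|\le 32$ by computing their correction terms from the Seifert structure and comparing them with those of an L-space surgery \cite{doig}. Ballinger, Hsu, Mackey, Ni, Ochse and Vafaee completed the prism case \cite{prism1,prism2,prism3}.

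With two or more singular fibers the space is toroidal, and much less was known. The surgery coefficient must be an integer \cite{boyerzhang,mm}. Miyazaki and Motegi described the Seifert fibered surgeries on non-hyperbolic knots \cite{mm}, and Eudave-Mu\~noz found hyperbolic knots with projective Seifert surgeries having two singular fibers \cite{em}; see \cite{dmm} for a general account. To our knowledge, no upper bound on the number of singular fibers was known. We prove:

\begin{thm}\label{thmfibers}
If a projective Seifert space is surgery on a knot in $S^3$, then it has at most two singular fibers.
\end{thm}

The multiplicities of a knot surgery over $\RP^2$ are relatively prime. Write $P(a,b;N)$ for the projective Seifert space with Seifert invariants $n_1/a$ and $n_2/b$, where $a,b\ge2$ are relatively prime and $n_1/a+n_2/b=N/ab$. Changing the sign of $N$ reverses the orientation.

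\begin{thm}\label{thmlist}
$P(a,b;N)$ is surgery on a knot in $S^3$ if and only if, after possibly exchanging $a$ with $b$ and changing the sign of $N$, one of the following holds. Here $\delta,\eta\in\{\pm1\}$.
\begin{enumerate}
\item $N=2ab\pm1$.
\item There are odd $q,s\ge3$ with $qs=2b+\eta$ and $as\equiv\delta \pmod b$, and
\[N=aq-\eta(as-\delta).\]
\item There are integers $q$ and $r\ge2$ and an odd $s\ge3$ with $qs=2b+\eta r$ and $b=ars\pm1$, and
\[N=aq-\eta b.\]
\item $4\mid b$, \ $a\equiv b/2\pm1\pmod b$, and $N=1$.
\item $(a,b;N)=(2,13;3)$, $(2,19;5)$, or $(2,23;13)$.
\end{enumerate}
\end{thm}

For instance, $P(2,3;N)$ is a knot surgery exactly when $|N|=11$ or $13$, and $P(2,5;N)$ exactly when $|N|=11$, $19$ or $21$. Family (1) comes from cables of torus knots. We construct knots for the other cases directly. They must overlap with the examples of \cite{em}, and we make no claim about which individual knots are new.

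\begin{cor}\label{cordet}
If $P(a,b;N)$ is surgery on $K$, then $|N|=\det K\le 2ab+1$. In particular, only finitely many projective Seifert spaces with two given multiplicities are knot surgeries.
\end{cor}

The analogous bound for prism manifolds was conjectured in \cite{doig}.

Our method is the comparison made in \cite{doig}. Doig observed that half of the correction terms of a prism manifold do not depend on the Euler number, while the others depend on it linearly. We extend this to any number of singular fibers. The first half are the correction terms of a connected sum of lens spaces, and they give Theorem~\ref{thmfibers}. The second half are expressed through averages of the first, and they turn Theorem~\ref{thmlist} into a question about Farey fractions. We also adapt a lattice argument of Greene \cite{greenecabling}. Differences of correction terms along a homology class were studied by Ni and Wu \cite{niwugenus}, and the periodicity of the Floer homology of a reducible surgery was exploited by Hom, Lidman and Zufelt \cite{hlz}.

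Section~\ref{sectseifert} describes the manifolds and constructs the knots. Section~\ref{sectd} computes the correction terms. Section~\ref{sectproofs} contains the proofs of the results above.

\section{Projective Seifert spaces as knot surgeries}\label{sectseifert}

\subsection*{Projective Seifert spaces}
Let $Y$ be a projective Seifert space with $k\ge1$ singular fibers, with invariants $n_i/a_i$ and $a_i\ge2$. Divide the base into a M\"obius band and a disk containing the cone points. This divides $Y$ into the twisted $I$-bundle $M$ over the Klein bottle and a Seifert fibered space $X$ over the disk. If $f$ is the regular fiber and $w$ lies over the core of the M\"obius band, then
\begin{equation}\label{eqnpi}
\pi_1(Y)=\left\langle w,f,c_1,\dots,c_k \;\middle|\; wfw^{-1}f,\ [c_i,f],\ c_i^{a_i}f^{n_i},\ w^{-2}c_1\cdots c_k\right\rangle .
\end{equation}
Put $A=a_1\cdots a_k$ and $N=A\sum n_i/a_i$. The group $H=H_1(Y)$ has order $4A$, and $f$ has order two in it. The image $H^0$ of $H_1(X)$ has index two and does not contain $w$.

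Filling $X$ along $f$ gives a connected sum of lens spaces
\[L=L_1\#\cdots\#L_k,\qquad H_1(L)=H^0/\langle f\rangle=\bigoplus_i \Z/a_i .\]
The class $c_i$ is the core of a Heegaard solid torus of $L_i$, and $2w=\sum c_i$ in $H_1(L)$. If $H$ is cyclic, then so is $H_1(L)$, and the $a_i$ are pairwise relatively prime. We assume from now on that they are. Then $Y$ is determined by the $a_i$ and $N$ \cite{seifert}. We quote two facts.

\begin{thm}\label{thmknown}
Every projective Seifert space is an L-space \cite{bgw}. If surgery on a knot in $S^3$ is a Haken Seifert fibered space, for example a projective one with $k\ge2$, then the coefficient is an integer \cite{boyerzhang,mm}.
\end{thm}

Suppose that $Y=P(a,b;N)$ is a knot surgery, with $a_1=a$ and $a_2=b$, and let $x\in H$ be the class of the dual knot. Since $x$ generates $H$, we have $x-w\in H^0$. Write the $L_2$ component of $x-w$ as $jc_2$. Write $L_2=\pm S^3_{b/q}(U)$, where $U$ is the unknot, in such a way that $c_2$ is the meridian of $U$. We say that the surgery has \emph{type $(q,j)$}. Reversing $x$ replaces $j$ by $-1-j$.

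\subsection*{Knots in lens spaces}
Write $\pm S^3_{b/q}(U)=V\cup_TV'$ with $T=\mathbb{R}^2/\Z^2$. The curve $\alpha=(b,q)$ bounds a disk in $V$, the curve $\beta=(0,1)$ bounds a disk in $V'$, and $c=(1,0)$ is isotopic to the core of $V'$.

\begin{lem}\label{lemtorus}
Let $b>2$. Let $C\subset T$ be the simple closed curve $(s,h)$, with $s\ge1$ and $r=|sq-hb|\ge1$. Suppose that $mb=ars\pm1$, where $a\ge2$. Then exactly one filling of the exterior of $C$ at distance $a$ from the meridian is a homology sphere. It is Seifert fibered with multiplicities $r,s,m$, so it is $S^3$ if one of these is $1$.
\end{lem}

\begin{proof}
The exterior fibers over the disk with multiplicities $r$ and $s$. The fiber is the framing $\lambda$ given by $T$, whose self-linking number is $\pm rs/b$. Filling along $u\mu+a\lambda$ adds a fiber of multiplicity $|u|$ and gives first homology of order $|ub\pm ars|$.
\end{proof}

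\subsection*{Projective surgeries}
The $(2,2ab\pm1)$-cable of the torus knot $T_{a,b}$ has cabling slope $4ab\pm2$. Hence $4ab$-surgery turns the cable space into a copy of $M$ \cite{gordon}. The rational longitude $f$ of this copy has slope $4ab/4=ab$ on the exterior of $T_{a,b}$, which is the fiber slope there. So the surgery is some $P(a,b;N)$. Our other examples come from the following construction.

\begin{lem}\label{lemconstruct}
Let $C$ be an oriented knot in $V\cup V'$, and let $R$ be a solid torus whose boundary meets $C$ in two points. Let $O\subset\partial R$ be a meridian of $R$ which misses $C$. An arc in $\partial R-O$ joining the two points divides $C$ into knots $C_{\rm in}\subset R$ and $C_{\rm out}$. Suppose that:
\begin{itemize}
\item[(i)] $C_{\rm out}$ is isotopic to $c$ in $V\cup V'$;
\item[(ii)] $C_{\rm in}$ is a closed 2-braid in $R$, and the core of $R$, oriented in the same direction, has class $jc$;
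\item[(iii)] the exterior of $C$ has an $S^3$ filling at distance $a\ge2$ from the meridian.
\end{itemize}
Then the knot $O\subset S^3$ has a surgery $P(a,b;N)$ of type $(q,j)$, for some $N$.
\end{lem}

\begin{proof}
Perform surgery on $O\subset V\cup V'$ with the framing given by $\partial R$. The torus $\partial R$ compresses to a sphere meeting $C$ twice. So $C$ becomes the connected sum of a closed 2-braid in $S^1\times S^2$ and the knot $c$ in $V\cup V'$. The exterior of the first summand is $M$, fibered by meridians. The exterior of the second is a solid torus, fibered by meridians with one singular fiber of multiplicity $b$. Thus the exterior of the sum fibers over the M\"obius band, and the filling in (iii) adds a fiber of multiplicity $a$.

Now work modulo $f$. The core of $R$ represents $w$. Since $[C]=2w+c$, we have $c_1=[C]$ and $c_2=-c$. The meridian of $O$ is the difference of longitudes of $R$ just inside and just outside $\partial R$. Hence we may take $x=w-jc=w+jc_2$.
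\end{proof}

For each of the cases (2)--(5) of Theorem~\ref{thmlist}, define $q$, $j$ and a curve $(s,h)$ by Table~\ref{table}.

\begin{table}[ht]
\[\begin{array}{l|cccc}
\text{case} & q & j & (s,h) & r\\ \hline
(2) & q & (s-1)/2 & (s,2) & 1\\
(3) & q & (s-1)/2 & (s,2) & r\\
(4) & b/2-1 & b/2-1 & (1,0) & b/2-1\\
(5),\ b=13 & 8 & 5 & (2,1) & 3\\
(5),\ b=19 & 12 & 8 & (2,1) & 5\\
(5),\ b=23 & 18 & 9 & (4,3) & 3
\end{array}\]
\caption{The parameters of the surgeries, with $r=|sq-hb|$.}\label{table}
\end{table}

\begin{prop}\label{propexist}
In each of the cases (2)--(5), some $P(a,b;N')$ is a knot surgery of the type $(q,j)$ given in Table~\ref{table}.
\end{prop}

\begin{proof}
Let $C$ be the curve $(s,h)$. In every case $ars\pm1=mb$ for some $m$, and one of $r,s,m$ is $1$. So (iii) holds by Lemma~\ref{lemtorus}, and it remains to find $R$.

In cases (2) and (3), $C=(2j+1,2)$ is obtained from $c$ by two Dehn twists along the curve $(j,1)$, which meets $c$ once. Let $R$ be a neighborhood of $(j,1)$.

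In cases (4) and (5), we have $2j+1=b-s$ and $jq\equiv1\pmod b$. Thus $\gamma=jc$ is the class of a core of $V$, and we may orient $C$ so that $[C]=2\gamma+c$. Recall that two points $P,P'$ in the squares of $T-(\alpha\cup\beta)$ determine a \emph{simple knot} $K(P,P')$. It is the union of a segment parallel to $\alpha$, pushed into $V$, and a segment parallel to $\beta$, pushed into $V'$. There is one simple knot in each homology class \cite{rasmussen}. For the class $sc$, the first segment meets the circle containing the second at the heights
\[\frac{iq}{b}=\frac{ih}{s}+\frac{ir}{bs},\qquad 0\le i\le s,\]
and the second segment is $[0,r/b]$. Since $rs<b$, the segments meet only at their ends. Their union is the curve $(s,h)$, so $C$ is a simple knot $K(P,P')$.

Since $[C]=2\gamma+c$, we may assume that $P$ is joined to a point $P''$ by a segment parallel to $\beta$ which crosses $\alpha$ twice, and $P''$ to $P'$ by a segment parallel to $\alpha$ which crosses $\beta$ once. Slide $P$ and $P'$ along these segments until both are next to $P''$, and take $R=V$. Then $C_{\rm in}$ is $K(P,P'')$ pushed into $V$. It consists of an arc in a meridian disk and an arc winding monotonically twice around $V$, so it is a closed 2-braid. In the same way, $C_{\rm out}$ is $K(P'',P')$ pushed into $V'$, which is a closed 1-braid.
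\end{proof}

We will identify $N'$ in Section~\ref{sectproofs}.

\section{The correction terms}\label{sectd}

For a rational homology sphere $Y$, we let $H_1(Y)$ act on $\spinc(Y)$ by Poincar\'e duality. The correction terms $d(Y,\s)$ are invariant under conjugation and under $\spinc$ rational homology cobordism, and they add under connected sum \cite{osabs}. We write $\osc F=\max F-\min F$.

\subsection*{Correction terms of a knot surgery}
Put $u_p(i)=\dfrac{(2i-p)^2}{4p}-\dfrac14$.

\begin{thm}[\cite{osknot,oslens,osrational,niwucosmetic}]\label{thmsurgery}
Let $K$ be a knot in a homology sphere $Z$, and let $p>0$ be an integer. There is a labeling of $\spinc(Z_p(K))$ by $\Z/p$ in which adding the dual knot adds $1$, conjugation is $i\mapsto-i$, and the following hold for $0\le i\le p/2$.
\begin{itemize}
\item[(a)] If $p\ge 2g(K)$, then $d(Z_p(K),i)\equiv u_p(i)\pmod 2$, and $d(Z_p(K),i)=d(Z)+u_p(i)$ for $i\ge g(K)$.
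\item[(b)] If $Z=S^3$, then $d(S^3_p(K),i)=u_p(i)-2V_i$, where $V_0\ge V_1\ge\cdots\ge0$ are integers.
\item[(c)] If $S^3_p(K)$ is an L-space, then the symmetrized Alexander polynomial $\sum\Delta_iT^i$ has degree $g(K)$ and coefficients in $\{0,\pm1\}$, and $V_i=\sum_{l\ge1}l\Delta_{i+l}$.
\end{itemize}
\end{thm}

In the situation of (c), suppose that $g(K)<p/2$, and read the indices of the $\Delta_i$ modulo $p$. Taking second differences gives
\begin{equation}\label{eqnsecond}
d(i+1)-2d(i)+d(i-1)=\frac2p-2\Delta_i \qquad\text{for all } i\in\Z/p .
\end{equation}

\subsection*{Correction terms of a lens space}
Let $0<q<b$ and $\theta=q/b$. The $\spinc$ structures of $S^3_{b/q}(U)$ are labeled by $\Z/b$ so that adding the meridian $c$ adds $q$. The recursion of \cite[Proposition~4.8]{osabs} gives
\begin{equation}\label{eqnlens}
d(t+q)-d(t)=\frac{2t+1-b}{b},\qquad 0\le t<b .
\end{equation}
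In particular, the Fourier coefficient of $d$ at each non-trivial character is non-zero. Define
\[D_j(t)=d(t+jq)-d(t),\qquad S_{j,j'}(t)=D_j(t+j'q)-D_j(t).\]
For $1\le n<b$, the \emph{$n$-neighbors} of $\theta$ are the closest fractions below and above $\theta$ whose denominators are at most $n$.

\begin{lem}\label{lemlens}
\begin{itemize}
\item[(a)] $S_{j,j'}$ has mean zero and is congruent to $2jj'\theta$ modulo $2$. It is constant if and only if $b$ divides $j$ or $j'$.
\item[(b)] Let $j\ge1$, $j'\in\{j,j+1\}$ and $j+j'\le b$. If $S_{j,j'}$ takes at most two values, then the smaller denominator of the two $(j+j'-1)$-neighbors of $\theta$ is $j$ or $j'$.
\item[(c)] Let $s\ge2$ be prime to $h$, and let $r=|sq-hb|$ satisfy $0<rs<b$. Then $\osc D_s\ge 2+2(rs-r-s)/b$.
\end{itemize}
\end{lem}

\begin{proof}
The congruence in (a) follows from (\ref{eqnlens}). For the last claim of (a), take the Fourier coefficient at a faithful character.

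Let $Q_j=\{0,q,\dots,(j-1)q\}\subset\Z/b$. By (\ref{eqnlens}),
\begin{equation}\label{eqnjump}
D_j(t+1)-D_j(t)=\begin{cases}2j/b-2 & \text{if } -t-1\in Q_j,\\ 2j/b&\text{otherwise.}\end{cases}
\end{equation}
In (b), it follows that $S_{j,j'}$ jumps by $2$ at the points of $Q_j$ and by $-2$ at the points of the disjoint set $Q_j+j'q$. If it takes only two values, these sets alternate around the circle.

Put $n=j+j'-1$, and let $u$ and $v$ be the denominators of the lower and upper $n$-neighbors. Consider the points $i\theta\in\mathbb{R}/\Z$ for $0\le i\le n$. By the three gap theorem \cite{sos}, the point with index $i$ is followed by the one with index $i+u$ if $i+u\le n$, with index $i-v$ if $i\ge v$, and with index $i+u-v$ otherwise. Consecutive points cannot both have index less than $j$. The index $0$ lies between $v$ and $u$, so $u,v\ge j$. If $u,v>j'$, then $n+1-u$ is followed by $n+1-v$, and both are less than $j$. This proves (b).

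For (c), assume $sq-hb=r$, the other sign being symmetric. For $0\le i<s$, the point $i\theta$ is $ih/s$ moved forward by $ir/bs<1/s$. Let $I\subset\Z/b$ be the interval running forward from $(s-1)q$ to $0$, including both ends. If it contains $l+1$ points of $Q_s$, then $|I|=(lb-(s-1)r)/s+1$. Hence
\[|I\cap Q_s|-s|I|/b=1+(rs-r-s)/b.\]
Summing (\ref{eqnjump}) over $-t-1\in I$ proves (c).
\end{proof}

\subsection*{Correction terms of a projective Seifert space}
For a non-trivial character $\chi$ of $H_1(Y)$, let $\tau^\chi(Y)$ be the Reidemeister torsion, computed with fixed lifts of the cells. It is zero if the twisted complex is not acyclic. Our convention is that a solid torus with core $\gamma$ has torsion $(\chi(\gamma)-1)^{-1}$; see \cite{turaev}. We write $\doteq$ for equality up to a factor $\pm\chi(h)$, where the sign and the class $h$ do not depend on $\chi$. Rustamov's formula relating $d$ to the Turaev torsion has the following Fourier transform.

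\begin{thm}[\cite{rustamov}; see also \cite{greenewatson}]\label{thmtorsion}
If $Y$ is an L-space and $\s_0\in\spinc(Y)$, then $\sum_h d(Y,\s_0+h)\chi(h)\doteq2\tau^\chi(Y)$ for $\chi\ne1$.
\end{thm}

\begin{prop}\label{propd}
Let $Y$ and $L$ be as in Section~\ref{sectseifert}. There is an $H^0$-orbit in $\spinc(Y)$, whose elements we call \emph{even}, with an equivariant map $\pi$ to $\spinc(L)$. There is also a constant $\kappa=\pm N/4A$ such that
\begin{align}
d(Y,\s)=d(Y,\s+f)&=d(L,\pi\s) &&\text{for $\s$ even,}\label{eqneven}\\
d(Y,\s)+d(Y,\s+f)&=d(Y,\s+w)+d(Y,\s-w)+2\kappa &&\text{for $\s$ odd.}\label{eqnodd}
\end{align}
\end{prop}

\begin{proof}
Filling $M$ along $f$ gives $S^1\times S^2$. So $\partial(S^1\times B^3)$ is the union of $M$, a collar $\partial X\times I$, and a solid torus with meridian $f$. Glue $X\times I$ to $S^1\times B^3$ along the collar. The result is a rational homology cobordism $W$ from $L$ to $Y$ with $H_1(W)=H/\langle f\rangle$; compare \cite{prism3} for prism manifolds. The group $H^2(W)$ has order $2A$ and injects into $H^2(Y)$. For each curve $\gamma\subset X$, the annulus $\gamma\times I$ is dual to a class restricting to $\gamma$ at both ends. So the $\spinc$ structures which extend over $W$ form an $H^0$-orbit, and (\ref{eqneven}) follows.

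Let $\bar d(\s)$ be the average of $d(Y,\s)$ and $d(Y,\s+f)$. Let $F(\s)$ be $d(Y,\s)$ for $\s$ even, and the average of $d(Y,\s\pm w)$ for $\s$ odd. Let $\chi$ be a character with $\chi(f)=1$ which is non-trivial on $H^0$. Then $\chi(w)^2\ne1$, since $2w$ generates $H_1(L)$. Thus $M$, its boundary, and the solid torus $L-X$ are all acyclic. The relator $wfw^{-1}f$ gives $\tau^\chi(M)\doteq(\chi(w)+1)/(\chi(w)-1)$, and the core of $L-X$ is $2w$. By multiplicativity of torsion,
\[\tau^\chi(Y)\doteq(1+\chi(w))^2\,\tau^\chi(L).\]
By Theorem~\ref{thmtorsion}, the Fourier coefficients of $\bar d$ and $F$ at these characters agree up to $\doteq$. So for some sign and some $h\in H$, the function $\bar d(\s)\mp F(\s+h)$ depends only on the parity of $\s$.

We know that $\bar d=F$ on the even structures. If $h\notin H^0$, comparing Fourier coefficients on the even structures would give $|1+\chi(2w)|=2$ whenever $\tau^\chi(L)\neq0$. This fails when $\chi$ is non-trivial on exactly one summand of $L$. So $h\in H^0$. Then $F(\s)\mp F(\s+h)$ is constant on the even structures, and hence on the odd ones. Therefore $\bar d-F$ is a constant $\kappa$ on the odd structures, which is (\ref{eqnodd}).

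Finally, let $\chi_0$ be the character with kernel $H^0$. The Fourier coefficient of $d$ at $\chi_0$ is $\pm2A\kappa$. With integer coefficients twisted by $\chi_0$, we have $H_0(Y)=\Z/2$, and (\ref{eqnpi}) gives
\[H_1(Y)=\left\langle f,c_1,\dots,c_k \;\middle|\; a_ic_i+n_if,\ c_1+\dots+c_k\right\rangle,\]
a group of order $|N|\neq 0$. By duality, $H_2(Y)=\Z/2$ and $H_3(Y)=0$. So $|\tau^{\chi_0}(Y)|=|N|/4$, and Theorem~\ref{thmtorsion} gives $|\kappa|=|N|/4A$.
\end{proof}

\begin{ex}
Let $k=1$ and $L=S^3_3(U)$. The even correction terms are $\frac12,-\frac16,-\frac16$, and the averages of the odd pairs are $\frac16+\kappa$, $\frac16+\kappa$, $-\frac16+\kappa$. With $\kappa=-n/12$, this agrees with the values computed from plumbings in \cite{doig} for the prism manifolds with $|H_1|=12$.
\end{ex}

\section{The correction terms as an obstruction}\label{sectproofs}

In this section, $Y$ is a projective Seifert space with $k\ge2$ which is surgery on $K\subset S^3$. By Theorem~\ref{thmknown}, we may assume after taking mirror images that $Y=S^3_{4A}(K)$. Note that $A\ge6$. Let $x$ be the class of the dual knot. Then $f=2Ax$, and $z=2x$ generates $H_1(L)$. We first show that $L$ has the correction terms of an $A$-surgery.

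\begin{lem}\label{lemhalf}
There is a labeling of $\spinc(L)$ by $\Z/A$, in which adding $z$ adds $1$, such that
\[d(L,\pm n)=u_A(n)-2V'_n,\qquad V'_n=V_{A+2n},\qquad 0\le n\le A/2 .\]
Moreover, $V'_n-V'_{n+1}\in\{0,1\}$ for $n+1\le A/2$, and $V'_n=0$ for some $n\le(A-3)/2$. In particular, $g(K)<2A$.
\end{lem}

\begin{proof}
By Theorem~\ref{thmsurgery}(b),
\begin{equation}\label{eqnparity}
d(Y,i)-d(Y,i+2A)\equiv A-i\pmod2 .
\end{equation}
So the even structures are those with $i\equiv A\pmod 2$. Give $\pi(A+2n)$ the label $n$. Since $u_{4A}(A+2n)=u_A(n)$, the formula for $d(L,n)$ holds. By conjugation and (\ref{eqneven}), we have $d(Y,A-2n)=d(Y,A+2n)$. This gives the formula for $d(L,-n)$, and it also gives $V_{A-2n}=V'_n+n$. Since the $V_i$ are non-increasing, $0\le V'_n-V'_{n+1}\le1$.

The last claim follows Greene \cite{greenecabling}, with Elkies' theorem in place of Donaldson's. The linear plumbings bounded by the $L_i$ give a positive definite lattice $\Lambda$, of determinant $A$ and some rank $\rho$, with the following property \cite{osplumbed}. The $\spinc$ structures of $L$ are the classes of characteristic covectors $\xi$ modulo $2\Lambda$, and $4d=\rho-\min|\xi|^2$ on each class. Adjoin an orthogonal vector $\nu$ with $|\nu|^2=A$, and put
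\[\mathcal C=\left\{\xi+\tfrac{2n-A}{A}\,\nu \;:\; n\in\Z,\ \xi\text{ in the class labeled } n\right\}.\]
This is a coset of $2\Gamma$, where $\Gamma$ contains $\Lambda\oplus\Z\nu$ with index $A$. For $0\le n\le A$, the least norm in $\mathcal C$ with that $n$ is $\rho+1+8V'_{\min(n,A-n)}$. Every other norm exceeds one of these by a multiple of $8$.

For $\zeta\in\mathcal C$ and $v\in\Gamma$, comparing the norms of $\zeta$ and $\zeta+2v$ shows that $\zeta\cdot v+v\cdot v\in2\Z$. By polarization, $\Gamma$ is integral. It is therefore unimodular, and $\mathcal C$ is its set of characteristic vectors. None of these has norm less than the rank, so $\Gamma\cong\Z^{\rho+1}$ by \cite{elkies}. Choose $\zeta\in\{\pm1\}^{\rho+1}$ with $\zeta\cdot\nu=-\sum|\nu_i|$. It shows that $V'_n=0$ for $n=(A-\sum|\nu_i|)/2$. Since $\sum\nu_i^2=A\ge6$, we have $3\le\sum|\nu_i|\le A$. The genus bound follows from Theorem~\ref{thmsurgery}(c).
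\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmfibers}]
Let $E(n)=d(L,n+1)-d(L,n)$. By Lemma~\ref{lemhalf}, $E(-1-n)=-E(n)$, and
\[E(n)=\frac{2n+1-A}{A}+2(V'_n-V'_{n+1}),\qquad 0\le n\le A/2-1.\]
The last term is at most $2$, and it vanishes unless $n+1\le(A-3)/2$. So $|E|\le2-4/A$. Also,
\begin{equation}\label{eqnmod}
E(n)\equiv\frac{2n+1-A}{A}\pmod 2\qquad\text{for all } n.
\end{equation}

By additivity, $E=\sum E_i$, where $E_i$ is the corresponding difference for $L_i$ and depends only on $n$ modulo $a_i$. These residues are independent, so
\begin{equation}\label{eqnosc}
\sum_i\osc E_i=\osc E\le4-\frac8A .
\end{equation}
Changing $n$ by multiples of $A/a_i$ changes only $E_i$. By (\ref{eqnmod}), $E_i$ therefore takes $a_i$ distinct values which differ by multiples of $2/a_i$. So $\osc E_i\ge2-2/a_i$, and
\[\sum_{i=1}^k\Big(1-\frac1{a_i}\Big)\le2-\frac4A .\]
If $k\ge3$, the left side exceeds $2$ unless the multiplicities are $2,3,5$. In that case it is $2-1/A$. Hence $k=2$.
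\end{proof}

From now on $Y=P(a,b;N)$ and $A=ab$. We next use the odd structures. Write $\{\cdot\}$ for the fractional part.

\begin{lem}\label{lemN}
We have $|N|=\det K$. Write $x-w=j_1c_1+j_2c_2$ in $H_1(L)$. Then $j_i\equiv0$ or $-1\pmod{a_i}$ for at least one $i$. If this holds for both, then $|N|=2A\pm1$. If the surgery has type $(q,j)$ with $j\not\equiv0,-1\pmod b$, then $S_{j,j+1}$ takes exactly two values on $L_2$, and
\begin{equation}\label{eqnN}
\pm N=4A\left\{\frac{j(j+1)q}{b}\right\}-2A+\epsilon,
\end{equation}
where $\epsilon=\pm1$ and $\epsilon\equiv-a(2j+1)^2q\pmod b$.
\end{lem}

\begin{proof}
By Lemma~\ref{lemhalf}, (\ref{eqnsecond}) applies. Its alternating sum shows that the Fourier coefficient $\pm2A\kappa$ of $d$ at $\chi_0$ is $\pm\frac12\det K$. So $|N|=\det K$.

Let $\s$ be odd, with label $i$. Subtract the equations (\ref{eqnsecond}) for $i$ and $i+2A$. By (\ref{eqneven}), we get $\Delta_i-\Delta_{i+2A}=d(Y,i)-d(Y,i+2A)$, which is odd by (\ref{eqnparity}). Hence $\Delta_i+\Delta_{i+2A}=\pm1$. Now average the same two equations and apply (\ref{eqnodd}):
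\[d(Y,\s+x)+d(Y,\s-x)-d(Y,\s+w)-d(Y,\s-w)=2\kappa+\frac1{2A}\pm1 .\]
All four structures on the left are even. Since $2w=c_1+c_2$, the left side is the sum of the functions $S_{j_i,j_i+1}$ of the two lens spaces, evaluated at $\pi(\s-x)$. A sum of two non-constant functions of independent variables takes at least three values. So one of the two functions is constant, and Lemma~\ref{lemlens}(a) gives the claim about $j_i$. A constant $S_{j_i,j_i+1}$ is zero. If both are zero, then $4A\kappa=\mp2A-1$.

In the remaining case, choose $q$ so that $L_2=S^3_{b/q}(U)$ as oriented manifolds. Then $S_{j,j+1}$ takes both values $2\kappa+\frac1{2A}\pm1$. By Lemma~\ref{lemlens}(a), the larger one is $2\{j(j+1)q/b\}$. This gives (\ref{eqnN}) with $\epsilon=-1$.

Write $L_1=S^3_{a/q_1}(U)$ in the same way. We have $z=\pm c_1+(2j+1)c_2$. Computing the second difference of $d(L,\cdot)$ along $z$ by Lemma~\ref{lemlens}(a) and by (\ref{eqnmod}) gives
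\begin{equation}\label{eqnlink}
\frac{q_1}{a}+\frac{(2j+1)^2q}{b}\equiv\frac1A\pmod1 .
\end{equation}
So $a(2j+1)^2q\equiv1\pmod b$, as required. Replacing $q$ by $-q$ changes the sign of $\epsilon$ and of the whole right side of (\ref{eqnN}). Hence the formula holds for either orientation of $L_2$.
\end{proof}

For the next lemma, assume we are in the last case of Lemma~\ref{lemN}, with $L_2=S^3_{b/q}(U)$, $0<q<b$ and $\theta=q/b$. Put $\sigma=2j+1$, which is prime to $b$. After possibly reversing $x$, we may assume that $3\le\sigma<b$. Let $s=\min(\sigma,b-\sigma)$.

\begin{lem}\label{lemcable}
One of the $(2s-1)$-neighbors of $\theta$ has the form $h/s$ in lowest terms, and the other has denominator at least $s$. Put $r=|sq-hb|$, taking the nearer neighbor if $s=1$. Then $r=1$, or $s=1$, or $b=ars\pm1$.
\end{lem}

\begin{proof}
The $L_2$ component of $z$ is $\pm sc_2$. So (\ref{eqnosc}) and the bound $\osc E_1\ge2-2/a$ give
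\begin{equation}\label{eqnbound}
\tfrac12\osc D_s\le1+\frac1a-\frac4A .
\end{equation}
The function $\frac12S_{s,s}$ is bounded in absolute value by the same quantity, and it is congruent to $s^2\theta$ modulo $1$. By (\ref{eqnlink}), $s^2\theta$ is at distance at least $1/a-1/A$ from the integers. So $\frac12S_{s,s}$ can take only the values $\{s^2\theta\}$ and $\{s^2\theta\}-1$. Lemma~\ref{lemlens}(b) gives the first claim. The two neighbors are at most $1/s^2$ apart, so $rs<b$.

By (\ref{eqnlink}), $ars\pm1=mb$ for some $m\ge1$. The integers $r,s,m$ are pairwise relatively prime. Suppose that all three are at least $2$. Lemma~\ref{lemlens}(c) and (\ref{eqnbound}) give
\begin{equation}\label{eqngenus}
a(rs-r-s)\le b-4 .
\end{equation}
Multiplying by $m/a$ gives $m(rs-r-s)<rs$, that is, $1/r+1/s+1/m>1$. Hence $\{r,s,m\}=\{2,3,5\}$.

To exclude this, represent $z$ by the connected sum of the core $c_1\subset L_1$ and the curve $C=(s,h)\subset L_2$. Second differences of $d$ modulo $2$ determine the linking form. So by (\ref{eqnmod}), this knot is dual to $+A$-surgery on a knot $K_0$ in a homology sphere $Z$. Its exterior is the union of the exterior of $C$ and a cable space of order $a$, whose fiber is the meridian. The integral filling which gives $Z$ turns the cable space into a solid torus. Thus $Z$ is the filling in Lemma~\ref{lemtorus}, namely $\pm\Sigma(2,3,5)$, and $K_0$ is the $(a,b)$-cable of the core of that filling. By (\ref{eqngenus}),
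\[2g(K_0)-1=a(rs-r-s)+b(a-1)\le A-4 .\]
So Theorem~\ref{thmsurgery}(a) applies. Its labeling agrees with that of Lemma~\ref{lemhalf}, because both satisfy (\ref{eqnmod}). Comparing the two formulas at $n=\lfloor A/2\rfloor$ gives $d(Z)=0$. But $d(\pm\Sigma(2,3,5))=\pm2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmlist}]
We first evaluate (\ref{eqnN}) on the types in Table~\ref{table}, all of which have $j\not\equiv0,-1\pmod b$. In cases (2) and (3), we have $sq-2b=\eta r$ and $r(j+1)<b$. So $1/(j+1)<q/b<1/j$, and the fractional part in (\ref{eqnN}) is $j(j+1)q/b-j$. Therefore
\[\pm N=(s^2-1)aq-2sab+\epsilon=\eta ars+\epsilon-aq,\qquad \epsilon\equiv-\eta ars\pmod b.\]
This is $\eta(as-\delta)-aq$ in case (2) and $\eta b-aq$ in case (3). In cases (4) and (5), we have $jq\equiv1\pmod b$, so $\pm N=4a(j+1)-2ab+\epsilon$ with $\epsilon\equiv-ars\pmod b$. This is $\pm1$ in case (4), and it is $-3$, $-5$, $-13$ in case (5).

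\medskip\noindent\textbf{Existence.}
By Proposition~\ref{propexist}, Lemma~\ref{lemN} and this calculation, the manifolds in (2)--(5) are knot surgeries. The cables of $T_{a,b}$ in Section~\ref{sectseifert} have determinants $2ab\pm1$, so by Lemma~\ref{lemN} they give both manifolds in (1).

\medskip\noindent\textbf{Necessity.}
By Lemma~\ref{lemN}, either (1) holds or, after possibly exchanging $a$ and $b$, we are in the setting of Lemma~\ref{lemcable}. It suffices to show that $(a,b)$ and the type $(\pm q,j)$ are as in one of the cases (2)--(5). By Lemmas~\ref{lemN} and \ref{lemlens}(b), one of the $(\sigma-1)$-neighbors of $\theta$ has denominator
\[n=(\sigma\pm1)/2.\]

\emph{Case 1: $\sigma=s$ or $r=1$.} There is a reduced fraction $h'/\sigma$ which is not separated from $\theta$ by any fraction of smaller denominator. If $\sigma=s$, take $h'=h$. Otherwise choose $h'$ with $\sigma q-h'b=\pm1$. In both cases $|\sigma q-h'b|=r$. The $(\sigma-1)$-neighbors of $\theta$ are then the Farey parents of $h'/\sigma$. So $h'n\equiv\pm1$, and hence $h'\equiv\pm2\pmod\sigma$. After possibly replacing $q$ by $b-q$, we have
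\[\sigma q=2b\pm r,\qquad \frac1{j+1}<\frac qb<\frac1j .\]
If $r=1$, then $q$ is odd, the inequalities exclude $q=1$, and (\ref{eqnlink}) gives $a\sigma\equiv\pm1\pmod b$. This is case (2), with $\sigma$ in the role of $s$. If $r\ge2$, then $s=\sigma\ge3$, and Lemma~\ref{lemcable} gives $b=ars\pm1$. This is case (3).

\emph{Case 2: $\sigma=b-s$ and $r\ge2$.} Choose $0<e\le b/2$ with $eq\equiv\pm1\pmod b$. If $e\le s$, then $e$ is the denominator of a $(2s-1)$-neighbor of $\theta$. By Lemma~\ref{lemcable} this forces $e=s$ and $r=1$. So $e>s$. Then $e$ and $b-e$ are both less than $\sigma$, and they are the denominators of the $(\sigma-1)$-neighbors. Hence $nq\equiv\pm1\pmod b$.

If $s=1$, then $n$ is $b/2$ or $b/2-1$. It is a unit modulo $b$, so $n=b/2-1$ and $4\mid b$. Since $n^2\equiv1$, we get $q\equiv\pm n$, and (\ref{eqnlink}) gives $a\equiv\pm n\pmod b$. This is case (4).

If $s\ge2$, then $b=ars\pm1\ge2rs-1$. Multiplying $2n=b-s\pm1$ by $q$ gives $q\equiv\pm(r\pm2)\pmod b$. Multiplying this by $s$ shows that $b$ divides one of the four numbers $s(r\pm2)\pm r$. They are non-zero, since $r$ and $s$ are relatively prime. All but $s(r+2)+r$ are less than $2rs-1$ in absolute value, and that one is less than $2b$. So
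\[rs+2s+r=b=ars\pm1 .\]
For $a\ge3$ this would give $(r-1)(2s-1)\le2$, which is impossible. So $a=2$, and $(r-2)(s-1)$ is $1$ or $3$. The solutions are $(r,s,b)=(3,2,13)$, $(5,2,19)$ and $(3,4,23)$. In each, $j=(b-s-1)/2$, and $\pm q$ is determined by $sq\equiv\pm r\pmod b$. This is case (5).
\end{proof}

Corollary~\ref{cordet} follows directly from Lemma~\ref{lemN}.

\section{Conjectures}

Our argument says nothing about Seifert fibered spaces over $S^2$ with four or more singular fibers, since in general we have no rational homology cobordism from such a space to a sum of lens spaces. Four singular fibers do occur, by surgery on connected sums of two torus knots \cite{kt}. Those surgeries are not L-spaces, and we expect the following companion to Theorem~\ref{thmfibers}.

\begin{conj}
A Seifert fibered L-space over $S^2$ which is surgery on a knot in $S^3$ has at most three singular fibers.
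\end{conj}

Theorem~\ref{thmlist} determines the manifolds but not the knots. All the knots in Lemma~\ref{lemconstruct} bound once-punctured Klein bottles, as do the cables in family (1). A first step toward classifying the knots would be to show that this is forced.

\begin{conj}
If $P(a,b;N)$ is surgery on $K\subset S^3$, then $K$ bounds a once-punctured Klein bottle whose boundary slope is the surgery slope.
\end{conj}

\end{document}
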